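\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{rema}{Remark}
\newtheorem{Defi}{Definition}

\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\DR}{\mathrm{DR}}
\begin{document}
\title{Varieties carrying the Hodge structure of a very general hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}
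If a variety dominates a variety of general type of the same dimension, it is
itself of general type, since pluricanonical forms can be pulled back. A
correspondence, or a morphism of Hodge structures, transports canonical forms but
not pluricanonical ones. We show in this paper that for very general hypersurfaces
the conclusion nevertheless holds: it is forced by the Hodge structure alone.

We work over $\C$, varieties are irreducible, and $d\geq2$. For a smooth
hypersurface $X\subset\PP^{d+1}$ we put $H(X)=H^d(X,\Q)_{prim}$. The following
terminology comes from \cite{voisin}.

\begin{Defi}
Let $K\rightarrow B$ be a smooth projective morphism with connected fibers of
dimension $r\geq1$, where $B$ is a smooth variety of dimension $d-r$. This family
rationally sweeps out a $d$-dimensional variety $Z$ if there is a dominant
rational map $K\dashrightarrow Z$.
\end{Defi}

The main result is the following.

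\begin{theo}\label{main}
Let $X\subset\PP^{d+1}$ be a very general hypersurface of degree $N\geq d+3$. Let
$Z$ be a smooth projective variety of dimension $d$ admitting a non-zero morphism
of Hodge structures
$$H(X)\rightarrow H^d(Z,\Q).$$
Then $Z$ is of general type. More precisely, if a family rationally sweeps out
$Z$, the geometric genus $p$ of its fibers satisfies
$$p\geq2\qquad\mbox{and}\qquad d\,p^2>N-d-2.$$
\end{theo}

\begin{rema}
The condition $N\geq d+3$ says that $X$ is of general type, so it is optimal. The
morphism need not be algebraic, and no assumption is made on the number of moduli
of the fibers.
\end{rema}

For example, the Hodge structure of a very general quintic surface occurs in no
elliptic surface. For zero-cycles we obtain:

\begin{coro}\label{chow}
Let $X$ be as in Theorem \ref{main}, and let $Z$ be smooth projective of dimension
$d$. If some $\Gamma\in CH^d(Z\times X)$ induces a surjection
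$CH_0(Z)_0\rightarrow CH_0(X)_0$, then $Z$ is of general type.
\end{coro}

The closest earlier result known to us is due to Voisin \cite[Theorem 3]{voisin}.
She proved that $Z$ is not swept out by elliptic curves if $N\geq2d+2$, nor by
curves of genus $g\geq2$ if $N\geq2d-2+3g$. Her method rests on Nori's
connectivity theorem \cite{nori}, and applies to fibers with few moduli. Products
of varieties of smaller dimension can be excluded by the Mumford--Tate arguments
of Deligne \cite{deligne} and Schoen \cite{schoen}, but those arguments do not
reach non-isotrivial fibrations.

The first step toward Theorem \ref{main} is a sharper form of Voisin's theorem.

\begin{theo}\label{moduli}
Let $\cY\rightarrow\cS$ be a family of smooth projective varieties of dimension
$r$, with $1\leq r\leq d$ and $\dim\cS=C$. Assume that $N\geq d+2$ and
\begin{equation}\label{estim}
rN\geq d+2+C.
\end{equation}
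If $X\subset\PP^{d+1}$ is very general of degree $N$, then there is no non-zero
morphism of Hodge structures $H(X)\rightarrow H^d(Z,\Q)$, where $Z$ is a smooth
projective $d$-fold rationally swept out by a pull-back of $\cY$.
\end{theo}

In \cite[Theorem 1]{voisin}, the right-hand side of (\ref{estim}) has the extra
term $d-r$, and a second inequality is required. As in that paper, we fix a member
of $\cY$ and let $X$ move. The gain comes from a version of Nori's theorem with
coefficients, which absorbs the directions of $B$ along which the fiber is
constant.

Theorem \ref{moduli} does not directly apply to an Iitaka fibration, whose fibers
may have very many moduli. The second step is to show that fibers of small
geometric genus cannot use these moduli. The linear relations in the Jacobian ring
of $X$ restrict the variation of one holomorphic form on the fibers. The
Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT} then bounds the rank of the
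whole period map.

Voisin asks in the introduction of \cite{voisin} whether her statements on
zero-cycles hold for all smooth hypersurfaces of degree $N\geq2d+2$. The answer is
negative for every $d\geq4$, up to exponentially large degrees.

\begin{theo}\label{fermat}
Let $X$ be the Fermat hypersurface of dimension $d\geq3$ and degree $N<2^d$. There
exist a smooth projective $d$-fold $Z$ with an elliptic fibration, and a
correspondence $\Gamma\in CH^d(Z\times X)$, such that
$\Gamma_*:CH_0(Z)_0\rightarrow CH_0(X)_0$ is surjective.
\end{theo}

Taking covers of the fibers, one gets the same statement for fibrations in curves
of any genus $g\geq1$. In particular, ``very general'' cannot be replaced by
``smooth'' in Theorem \ref{main} or Corollary \ref{chow}.

\begin{rema}
We do not decide whether a very general Calabi--Yau hypersurface of dimension
$\geq3$ is swept out by elliptic curves. This is the question to which Lang's
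conjecture \cite{lang} for these hypersurfaces is reduced in \cite{voisin}. In that
case $N=d+2$ and $r=C=1$, and (\ref{estim}) fails by one. For $d=2$ it must fail,
since quartic surfaces are swept out by elliptic curves \cite{MM}.
\end{rema}

Section \ref{s1} contains the connectivity statement with coefficients. Theorem
\ref{moduli} is proved in section \ref{s2}, and Theorem \ref{main} in section
\ref{s3}. Section \ref{s4} deals with zero-cycles and Fermat hypersurfaces.

\section{\label{s1}Nori's connectivity theorem with coefficients}
We assume $N\geq d+2$ and put $k=N-d-2$. Let $S$ be the polynomial ring in $d+2$
variables, $U\subset S^N$ the set of equations of smooth hypersurfaces, and
$R_f=S/J_f$ the Jacobian ring of $f\in U$. By \cite{CG},
$$H^{d-l,l}(X_f)_{prim}\cong R_f^{k+lN},$$
and the infinitesimal variation of Hodge structure is multiplication by $R_f^N$,
up to non-zero constants.

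A {\it chart} will be a smooth quasi-projective variety $M$ with a morphism
$m\mapsto f_m$ to $U$, such that the Kodaira--Spencer map
$T_{M,m}\rightarrow R^N_{f_m}$ is an isomorphism at every point. We write $H$ for
the variation of Hodge structure with fibers $H_m=H(X_{f_m})$, and for its
pull-backs.

The connected algebraic monodromy group over $U$ is the full special orthogonal or
symplectic group \cite{beauville}. The same holds over any chart, because
$GL_{d+2}\times M\rightarrow U$ is dominant. So $H$ is an irreducible local
system, and for very general $m$ the Hodge structure $H_m$ is simple, with
endomorphism algebra $\Q$.

\begin{lemm}\label{koszul}
Let $Q\subset R_f^N$ be a subspace of codimension $\nu$. If $j\geq s+\nu$, the
Koszul complex
$$\bigwedge^{s+1}Q\otimes R_f^{j}\rightarrow\bigwedge^{s}Q\otimes R_f^{j+N}
\rightarrow\bigwedge^{s-1}Q\otimes R_f^{j+2N}$$
is exact.
\end{lemm}
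{\bf Proof.} The inverse image $\widetilde Q\subset S^N$ of $Q$ has codimension
$\nu$, and has no base point since it contains $J_f^N$. Green's theorem
\cite{green} says that for such a subspace, the Koszul complex of $S$ is exact at
$\bigwedge^s\widetilde Q\otimes S^{j+N}$ whenever $j\geq s+\nu$.

The partial derivatives of $f$ form a regular sequence, so $R_f$ has a resolution
whose $i$-th term is a sum of copies of $S(-i(N-1))$. Exactness at
$\bigwedge^s\widetilde Q\otimes R_f^{j+N}$ therefore follows from exactness at
$\bigwedge^{s-i}\widetilde Q\otimes S^{j+N+i}$ for all $i\geq0$, which Green's
theorem provides. Finally $J_f^N$ acts by zero on $R_f$, so the complex for $Q$ is
a direct summand of the complex for $\widetilde Q$. \cqfd

Let $L$ be an admissible variation of mixed Hodge structure on a smooth
quasi-projective variety $T$. We use the same letter for the associated algebraic
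vector bundle. The de Rham complex $\DR(L)$ is filtered by
$F^a\DR(L)=\Omega_T^\bullet\otimes F^{a-\bullet}L$, and we write $\theta$ for the
$\mathcal{O}_T$-linear differential of $\Gr_F\DR(L)$. We use the following results
of Saito \cite{saito}; for (H2) see \cite[3.11]{saito} and \cite{FFS}.

\begin{itemize}
\item[(H1)] The groups $H^s(T,L)$ carry functorial mixed Hodge structures. Their
weights are $\geq w+s$ if those of $L$ are $\geq w$.

\item[(H2)] Let $\overline T$ be a smooth projective compactification with simple
normal crossing boundary. The Hodge filtration extends by subbundles to Deligne's
canonical extension of $L$. The resulting logarithmic de Rham complex
$\DR_{\log}(L)$ computes $H^s(T,L_\C)$ with its Hodge filtration, and its spectral
sequence degenerates at $E_1$. In particular, a class in $F^aH^s(T,L_\C)$ comes
from $\mathbb{H}^s(T,F^a\DR(L))$. If $T$ is affine, it is represented by a closed
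algebraic section of $\Omega_T^s\otimes F^{a-s}L$.

\item[(H3)] Over a dense open set of the target of a morphism $\pi$, the
$R^i\pi_*L$ are admissible variations and commute with base change. Leray spectral
sequences are compatible with mixed Hodge structures. If $\pi$ is smooth and
projective, then $R\pi_*\Q\cong\bigoplus R^i\pi_*\Q[-i]$ in the derived category
of mixed Hodge modules.
\end{itemize}

For $W=\Q$, part i) of the next theorem is essentially
\cite[Theorem 4 i)]{voisin}. Deducing ii) from i) by Hodge symmetry is Nori's idea
\cite{nori}.

\begin{theo}\label{connect}
Let $T$ be a smooth locally closed subset of pure codimension $\nu$ in a chart.
Let $W$ be an admissible variation on $T$ with weights $\geq w$ and $F^{w+1}W=0$.
Suppose that for some integer $r\geq1$
$$w+s\leq d-r,\qquad s+\nu\leq rN-d-2.$$
Then:

i) $F^dH^s(T,W\otimes H)=0$.

ii) $\Gr_F^{w+s}H^s(T,W\otimes H)=0$.
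\end{theo}
{\bf Proof.} i) By (H2) it is enough to show that $\Gr_F^a\DR(W\otimes H)$ is
exact in all degrees $i\leq s$ when $a\geq d$. Filter this complex by the Hodge
degree in $W$. The graded pieces are
$$\Gr_F^bW\otimes\Gr_F^{a-b}\DR(H),\qquad b\leq w.$$
The term of degree $i$ of $\Gr_F^{a-b}\DR(H)$ is $\Omega_T^i\otimes H^{l,d-l}$,
where
$$l=a-b-i\geq d-w-s\geq r.$$
At a point $m\in T$, the dual of the complex around this term is the complex of
Lemma \ref{koszul} around $\bigwedge^iT_{T,m}\otimes R_{f_m}^{k+lN}$. It is exact
because
$$k+(l-1)N\geq rN-d-2\geq i+\nu.$$

ii) By (H1) the weights of $H^s(T,W\otimes H)$ are $\geq d+w+s$. So a non-zero
Hodge number $h^{w+s,b}$ must have $b\geq d$. But then $h^{w+s,b}=h^{b,w+s}=0$ by
i). \cqfd

\section{\label{s2}Proof of Theorem \ref{moduli}}
Fix $r$ with $1\leq r\leq d$ and put $e=d-r$. Consider a chart $M$, a smooth
morphism of varieties $\cB\rightarrow M$ with fibers $B_m$ of dimension $e$, and a
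variation of rational Hodge structure $V$ of weight $r$ on $\cB$. We always assume
that $V$ is polarizable, has an integral structure, and has Hodge types $(a,b)$
with $a,b\geq0$.

Let $\gamma\in H^e(\cB,V\otimes H)$ be a Hodge class, by which we mean the image
of a generator under a morphism of mixed Hodge structures from $\Q(-d)$. By
restriction, and using the intersection form on $H_m$, it gives morphisms of mixed
Hodge structures
$$\gamma_m:H_m\rightarrow H^e(B_m,V).$$
Over a dense open set of $M$ these form a morphism of local systems. Since $H$ is
irreducible, they are all zero or all injective there.

\begin{Defi}
The Hodge class $\gamma$ is essential if $\gamma_m\neq0$ for general $m$, and this
remains true when $\cB$ is replaced by any dense Zariski open subset.
\end{Defi}

An essential class stays essential on a dense open subset and, by the trace map,
on a connected finite \'etale cover. If $V$ is a direct sum, one of the components
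of an essential class is essential.

\begin{lemm}\label{spread}
Consider one of the following conditions on families of $r$-dimensional varieties:
the fibers have a given geometric genus $p$; or the family is a pull-back of a
given $\cY\rightarrow\cS$. Let $U'$ be the set of $f\in U$ such that $H(X_f)$ has
a non-zero morphism to $H^d(Z,\Q)$, for some smooth projective $Z$ rationally
swept out by a family satisfying the condition.

Assume that $U'$ is not contained in a countable union of proper closed algebraic
subsets of $U$. Then there exist $\cB\rightarrow M$ as above, a smooth projective
family $\pi:\cK\rightarrow\cB$ satisfying the condition, and an essential class
for $V=R^r\pi_*\Q$.
\end{lemm}
{\bf Proof.} We may discard those $f$ for which $H(X_f)$ is not simple. Let
$K\rightarrow B$ sweep out $Z$, and let $\overline K$ be a smooth projective
compactification of $K$. The pull-back $H^d(Z,\Q)\rightarrow H^d(\overline K,\Q)$
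is injective on holomorphic forms, and $H^{d,0}(X_f)\neq0$. So we get a non-zero
morphism
$$u:H(X_f)\rightarrow H^d(\overline K,\Q).$$

The data $(K\rightarrow B,\overline K)$, together with the map $B\rightarrow\cS$
in the second case, are the members of countably many algebraic families. For each
of these, the locus of Hodge classes $u$ is a countable union of algebraic
varieties \cite{CDK}. By assumption, one of these varieties dominates $U$ and has
$u\neq0$. A suitable locally closed subvariety through a general point of it is a
chart $M$. We thus obtain a smooth projective family
$\overline\cK\rightarrow M$, an open subset $\cK$ with a factorization
$\cK\stackrel{\pi}{\rightarrow}\cB\rightarrow M$, and a flat family of injective
morphisms $u_m:H_m\rightarrow H^d(\overline K_m,\Q)$.

By (H3), the $u_m$ come from a Hodge class in $H^d(\overline\cK,H)$. We restrict
it to
$$H^d(\cK,H)\cong\bigoplus_iH^{d-i}(\cB,R^i\pi_*\Q\otimes H),$$
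and let $\gamma$ be the component with $i=r$.

To see that $\gamma$ is essential, let $B'\subset B_m$ be a dense open subset and
let $0\neq\eta\in H_m^{d,0}$. The holomorphic form $u_m(\eta)$ has a non-zero
class on any dense open subset of $\overline K_m$. So it gives a non-zero element
of
$$\bigoplus_iF^dH^{d-i}(B',R^i\pi_*\C).$$
On $B'$, the complex $F^d\DR(R^i\pi_*\Q)$ is zero if $i<r$, and is zero in degrees
$\leq d-i$ if $i>r$. Hence only the summand $i=r$ can be non-zero, and
$\gamma_m(\eta)$ does not vanish on $B'$. \cqfd

Theorem \ref{moduli} follows from Lemma \ref{spread} and the next proposition,
since the period map of a pull-back of $\cY$ has rank at most $\dim\cS$.

\begin{prop}\label{lower}
Suppose that $V$ has an essential class, and let $C$ be the generic rank of its
period map. Then $C>rN-d-2$.
\end{prop}
{\bf Proof.} Assume that $C\leq rN-d-2$, and let $\gamma$ be essential.

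\medskip
{\it Step 1: introducing coefficients.} By \cite[Theorem 1.1]{BBT}, a period map
is the composite of a dominant algebraic morphism to a quasi-projective variety
and a closed analytic immersion. Pass to a finite \'etale cover on which the
monodromy lies in a torsion-free arithmetic group, and shrink. Then $V$ is the
pull-back of a variation, still denoted by $V$, under a dominant morphism
$\cB\rightarrow\Sigma$, where $\Sigma$ is smooth of dimension $C$.

Let $\cT$ be the image of $\cB$ in $M\times\Sigma$. After shrinking again, we may
assume that $\cB$ and $\cT$ are smooth and affine, that the maps
$$h:\cB\rightarrow\cT,\qquad\cT\rightarrow M,\qquad q:\cT\rightarrow\Sigma$$
are smooth, and that the $R^ih_*\Q$ are admissible variations commuting with base
change. Let $c$ be the dimension of the fibers $T_m$ of $\cT\rightarrow M$, and
put $w=e-c$.

The fibers of $h$ are smooth and affine of dimension $w$. So $R^ih_*\Q=0$ for
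$i>w$, while $W:=R^wh_*\Q$ has weights $\geq w$ and $F^{w+1}W=0$. Put
$L=W\otimes H$. The edge map of the Leray spectral sequence sends $\gamma$ to a
class
$$\gamma'\in F^dH^c(\cT,V\otimes L).$$
The corresponding edge map $H^e(B_m,V)\rightarrow H^c(T_m,V\otimes W)$ is
injective, because $T_m$ is affine of dimension $c$. Hence
\begin{equation}\label{inj}
\gamma'_m:H_m\rightarrow H^c(T_m,V\otimes W)\quad\mbox{is injective for general }m.
\end{equation}
As $\gamma$ is essential, this remains true on any dense affine open subset of
$\cT$.

\medskip
{\it Step 2: vanishing along the fibers of $q$.} A fiber $\cT_t$ of $q$ is a
smooth locally closed subset of $M$ of codimension $C-c$. For $s\leq c$ we have
$w+s\leq d-r$ and $s+(C-c)\leq rN-d-2$. So Theorem \ref{connect} gives
\begin{equation}\label{van}
\Gr_F^{w+s}H^s(\cT_t,L)=0\quad\mbox{for }s\leq c.
\end{equation}

Choose a compactification $\overline\cT$ as in (H2), on which $q$ extends to a
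morphism $\overline q$ to a compactification of $\Sigma$. Lift $\gamma'$ to
$\mathbb{H}^c(\overline\cT,F^d\DR_{\log}(V\otimes L))$. Now replace $\Sigma$ by a
small dense affine open subset, and $\overline\cT$, $\cT$, $\cB$ by its inverse
images. Then $\overline q:\overline\cT\rightarrow\Sigma$ is smooth and projective,
and the boundary has relative normal crossings. The canonical extension of
$V\otimes L$ is now the tensor product of $\overline q^*V$ with that of $L$.

Put $\cG=\Gr_F^e\DR_{\log}(L)$. In $\Gr_F^d\DR_{\log}(V\otimes L)$, the terms
involving $V^{a,r-a}$ with $a<r$ form a subcomplex. Dividing by it gives a
morphism of complexes
\begin{equation}\label{proj}
F^d\DR_{\log}(V\otimes L)\rightarrow\overline q^*V^{r,0}\otimes\cG.
\end{equation}
We claim that
\begin{equation}\label{zero}
\mathbb{H}^c(\overline\cT,\overline q^*V^{r,0}\otimes\cG)=0.
\end{equation}
Filter $\cG$ by the number of differentials coming from $\Sigma$. The graded
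pieces are
$$\overline q^*\Omega_\Sigma^i\otimes\Gr_F^{e-i}\DR_{\log,/\Sigma}(L)[-i],$$
where $\DR_{\log,/\Sigma}$ is the relative logarithmic complex. By (H2), the
hypercohomology in degree $c$ of this piece on the fiber over $t$ is
$$\Omega^i_{\Sigma,t}\otimes\Gr_F^{e-i}H^{c-i}(\cT_t,L).$$
It vanishes by (\ref{van}), since $e-i=w+(c-i)$. By cohomology and base change,
$R^c\overline q_*\cG=0$. As $\Sigma$ is affine, (\ref{zero}) follows from the
projection formula.

\medskip
{\it Step 3: restriction to $T_m$.} On the affine variety $\cT$, our lift of
$\gamma'$ is represented by a closed section $\delta$ of
$\Omega_\cT^c\otimes F^{r+w}(V\otimes W\otimes H)$. Take $m$ general and
$0\neq\eta\in H_m^{d,0}$. Since $\eta$ is orthogonal to $F^1H_m$, the class
$\gamma'_m(\eta)$ is represented by the contraction with $\eta$ of the component
of $\delta_{|T_m}$ in
\begin{equation}\label{top}
\Omega^c_{T_m}\otimes V^{r,0}\otimes F^wW\otimes H_m^{0,d}.
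\end{equation}

By (\ref{zero}), the image of $\delta$ under (\ref{proj}) is the differential of a
section of
$$\Omega_\cT^{c-1}\otimes V^{r,0}\otimes\Gr_F^{w+1}(W\otimes H).$$
As $F^{w+1}W=0$, this bundle involves only the $H^{l,d-l}$ with $l\geq1$. Along
$T_m$ the variation $H$ is constant, so the differential does not change $l$.
The component (\ref{top}) of $\delta_{|T_m}$ is therefore zero. Thus
$\gamma'_m(\eta)=0$, which contradicts (\ref{inj}). \cqfd

\section{\label{s3}Proof of Theorem \ref{main}}
We now bound the rank of the period map from above, in terms of the rank $p$ of
$V^{r,0}$. Recall from \cite{deligne} and \cite{andre} that the Mumford--Tate
group of $V_b$ takes a generic value $G$ outside a countable union of proper
analytic subsets. Points outside this union are called Hodge generic. The
connected algebraic monodromy group is a normal subgroup of the derived group
of $G$.

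Let $\gamma$ be an essential class. After a finite \'etale cover, the monodromy is
contained in $G$. Then sub-Hodge structures and endomorphisms of $V_b$ at a Hodge
generic point extend to the variation $V$. Passing to a direct summand, we may
assume that $V_b$ is simple. We may also assume that $\cB$ is affine.

The class $\gamma$ is represented by a closed section of
$\Omega_\cB^e\otimes F^r(V\otimes H)$. Its image in $\Gr_F^r$ has components
$$\delta_l\in H^0(\cB,\Omega_\cB^e\otimes V^{r-l,l}\otimes H^{l,d-l}).$$
We identify $H_m^{d,0}$ with $R^k_{f_m}=S^k$. Contracting $\delta_0$ with
$A\in S^k$ and restricting to the fibers $B_m$, we get a section
$$\phi(A)\in H^0(\cB,\Omega^e_{\cB/M}\otimes V^{r,0}),$$
which represents $\gamma_m(A)$ on each $B_m$. Locally we trivialize
$\Omega^e_{\cB/M}$, and regard $\phi(A)$ as a section of $V^{r,0}$.

\begin{lemm}\label{isotypic}
If $A\neq0$, the projection of $\phi(A)$ to each $G$-isotypic component of $V_\C$
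is a non-zero section. In particular $p\geq1$.
\end{lemm}
{\bf Proof.} The algebra $E=\mathrm{End}(V)$ is a division algebra. So for very
general $m$, the map $\alpha\mapsto\alpha\circ\gamma_m$ embeds $E$ in the space of
morphisms from $H_m$ to $H^e(B_m,V)$. As $H_m$ is simple with endomorphism algebra
$\Q$, the evaluation map
$$E\otimes_\Q H_m\rightarrow H^e(B_m,V)$$
is injective. Hence $\alpha\gamma_m(A)\neq0$, and so $\alpha\phi(A)\neq0$, for
every non-zero $\alpha\in E_\C$. The projectors onto the isotypic components
belong to $E_\C$. \cqfd

The next lemma is where the positivity of the canonical bundle of $X$ is used.

\begin{lemm}\label{linear}
Assume that $p\leq k$. For all $b\in\cB$, $\xi\in T_{\cB,b}$ and $A\in S^k$, we
have
$$\theta_\xi\,\phi(A)\in\theta(T_{\cB/M,b}\otimes V_b^{r,0}).$$
Consequently, for $A\neq0$, the local map $b\mapsto[\phi(A)]\in\PP(V_\C)$, defined
in a flat trivialization, has rank at most $ep+p-1$.
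\end{lemm}
{\bf Proof.} Since our representative of $\gamma$ is closed, we have
$$\theta_V\delta_0+\theta_H\delta_1=0\quad\mbox{in}\quad
\Omega_\cB^{e+1}\otimes V^{r-1,1}\otimes H^{0,d}.$$
Let $m$ be the image of $b$ and put $R=R_{f_m}$. Let $\ell$ be a linear form on
$V_b^{r-1,1}$ vanishing on $\theta(T_{\cB/M,b}\otimes V_b^{r,0})$. The linear form
$\ell\circ\theta_\xi$ on $V_b^{r,0}$ depends only on the image $A'$ of $\xi$ in
$T_{M,m}=R^N$. This defines a linear map
$$\psi:R^N\rightarrow(V_b^{r,0})^*.$$

Evaluate the identity above on $(\xi,v_1,\ldots,v_e)$, where $(v_i)$ is a basis of
$T_{\cB/M,b}$, contract with $A$, and apply $\ell$. All terms containing some
$\theta_{v_i}$ disappear: on $V$ by the choice of $\ell$, and on $H$ because $H$
comes from $M$. What remains is
$$\psi(A')(\phi(A))=\mu(AA'),$$
where $\mu$ is a linear form on $R^{k+N}$, proportional to
$\ell(\delta_1(v_1,\ldots,v_e))$.

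The kernel $Q$ of $\psi$ has codimension at most $p\leq k$. By Lemma \ref{koszul}
with $s=0$, we have $Q\cdot R^k=R^{k+N}$. Hence $\mu=0$, and
$\ell(\theta_\xi\phi(A))=0$ for all $\xi$ and $A$. This is the first assertion.

By transversality, the differential of $[\phi(A)]$ takes values in
$F^{r-1}V_b/\C\phi(A)$. Its image in $V_b^{r-1,1}$ has dimension at most $ep$, and
$F^rV_b/\C\phi(A)$ has dimension $p-1$. This gives the second assertion. \cqfd

It remains to pass from one form to the whole Hodge structure. When $p=1$, the
conclusion of the next proposition is closely related to the integrability
condition studied in \cite{BFMT}. That condition is not automatic, which explains
the hypothesis on isotypic components.

\begin{prop}\label{upper}
Let $V$ be a polarizable integral variation of Hodge structure on a smooth variety
$\cB$, with generic Mumford--Tate group $G$. Assume that $F^{r+1}V=0$ and that
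$F^rV$ has rank $p$. Let $\omega$ be a holomorphic section of $F^rV$ on a ball in
$\cB$, with non-zero projection to every $G$-isotypic component of $V_\C$. If the
map $[\omega]$ to $\PP(V_\C)$ has generic rank $\rho$, then the period map of $V$
has rank at most $p\rho$.
\end{prop}
{\bf Proof.} We first explain how the Ax--Schanuel theorem will be used. Let
$\Delta\subset\cB$ be a small connected complex submanifold through a Hodge
generic point $b$, and let $Y$ be the smooth locus of its Zariski closure. Moving
$b$ slightly in $\Delta$, we may assume that $b\in Y$ and that $b$ is still Hodge
generic. The connected algebraic monodromy group $G_Y$ of $V_{|Y}$ is then normal
in the derived group of $G$. The local period map of $Y$ takes values in the flag
variety
$$\check D=G_Y(\C)\cdot F_b.$$

Let $\mathcal{A}\subset\check D$ be an irreducible closed subvariety. By
\cite[Theorem 1.1]{BT}, any component of the intersection of $Y\times\mathcal{A}$
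with the graph of the multivalued period map whose dimension exceeds
$\dim Y-\mathrm{codim}\,\mathcal{A}$ projects into a proper algebraic subvariety
of $Y$. Since $\Delta\cap Y$ is Zariski dense in $Y$, we get
\begin{equation}\label{AS}
\mathrm{codim}_{\check D}\,\mathcal{A}\leq\dim Y-\dim\Delta
\end{equation}
whenever $\mathcal{A}$ contains the image of the germ of $\Delta$ at $b$.

Let $\g$ be the complex Lie algebra of $G_Y$. The Hodge cocharacter at $b$ gives a
grading $\g=\bigoplus\g^j$, where $\g^j$ raises the first Hodge index by $j$. The
tangent space of $\check D$ at $F_b$ is $\g^{<0}$. Let $G_0\subset G_\C$ be the
centralizer of this cocharacter. It preserves each $\g^j$.

By the hypothesis on $\omega$, every irreducible $G_\C$-summand of $V_\C$ meets
$F^rV_b$ non-trivially. The intersection is the top graded piece of that summand,
so it is an irreducible $G_0$-module. We denote by $\lambda$ the local map
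$b\mapsto F^rV_b$ to the Grassmannian.

\medskip
{\it Step 1: $\lambda$ has rank at most $p\rho$.} Take $b$ very general in the
ball, and let $\Delta$ be the local fiber of $[\omega]$ through $b$. It has
codimension $\rho$, and $\omega$ is proportional along $\Delta$ to a flat vector
$\omega_1$. So the image of $\Delta$ lies in an irreducible component
$\mathcal{A}$ of
$$\{F\in\check D:\ \omega_1\in F^r\}.$$
By (\ref{AS}), $\mathcal{A}$ has codimension at most $\rho$. Its Zariski tangent
space at $F_b$ is contained in the annihilator of $\omega_1$ in $\g^{<0}$. This
annihilator therefore has codimension at most $\rho$.

The same bound holds for the annihilator of $\alpha g\omega_1$, where $g\in G_0$
and $\alpha\in\mathrm{End}_G(V_\C)$. These vectors span $F^rV_b$, because
$\omega_1$ has a non-zero projection to each isotypic component. So we can
complete $\omega_1$ to a basis $\omega_1,\ldots,\omega_p$ made of such vectors.
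The image of $T_{\Delta,b}$ in $\g^{<0}$ already kills $\omega_1$. Hence a
subspace of $T_{\Delta,b}$ of codimension at most $(p-1)\rho$ kills all the
$\omega_i$, that is, lies in the kernel of $d\lambda$. This proves Step 1.

\medskip
{\it Step 2: the period map has the same generic rank as $\lambda$.} Take again
$b$ very general, and now let $\Delta$ be the local fiber of $\lambda$. We define
$Y$, $\check D$ and $\g$ from this new $\Delta$. We must show that the period map
is constant on $\Delta$.

Let $O$ be the orbit of $F^rV_b$ under $G_Y(\C)$. Applying (\ref{AS}) to a fiber
of $\check D\rightarrow O$ gives $\dim\Delta\leq\dim Y-\dim O$. Since $\Delta$ is
a fiber of the local map $\lambda:Y\rightarrow O$, this map is submersive at some
point $y$ near $b$. Transversality at $y$ gives $\g\,F^rV_y\subset F^{r-1}V_y$. As
$F_y$ and $F_b$ are conjugate under $G_Y(\C)$, we obtain
\begin{equation}\label{depth}
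\g\,F^rV_b\subset F^{r-1}V_b.
\end{equation}

Choose a maximal torus of $G_0$, and a system of positive roots of $G_\C$ which
all have degree $\geq0$. The highest weight vectors of $V_\C$ then lie in
$F^rV_b$. Let $\g_i$ be the simple ideals of $\g$, and let $x_i\in\g_i$ be a
lowest root vector. The ideal $\g_i$ acts non-trivially on some irreducible
summand of $V_\C$. The highest weight of this summand pairs positively with the
coroot of the highest root of $\g_i$. Therefore
\begin{equation}\label{lowest}
x_i\,F^rV_b\neq0.
\end{equation}
By (\ref{depth}), each $x_i$ has degree $\geq-1$. Hence $\g^{<0}=\g^{-1}$.

The annihilator of $F^rV_b$ in $\g^{-1}$ is a $G_0$-module. If it were non-zero,
it would contain a root vector commuting with all negative root vectors of degree
$0$. As $\g^{-2}=0$, this vector would commute with all negative root vectors of
$\g$, and would be a multiple of some $x_i$. This contradicts (\ref{lowest}).

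So the equivariant map $\check D\rightarrow O$ has injective differential, hence
finite fibers. The period map is thus constant on $\Delta$. \cqfd

\noindent{\bf Proof of Theorem \ref{main}.} Here $k\geq1$. Fix a pair $(r,p)$ for
which the hypothesis of Lemma \ref{spread} holds. As there are countably many
pairs, it suffices to show that $p\geq2$ and $dp^2>k$. Both are clear if $p>k$, so
we assume $p\leq k$.

Lemma \ref{spread} and the reductions at the start of this section give a simple
variation $V$ with an essential class, and with $V^{r,0}$ of rank at most $p$. By
Lemma \ref{isotypic}, $p\geq1$. Let $C$ be the generic rank of the period map of
$V$. Lemmas \ref{isotypic} and \ref{linear} allow us to apply Proposition
\ref{upper} to $\omega=\phi(A)$. Together with Proposition \ref{lower}, this gives
\begin{equation}\label{both}
rN-d-2<C\leq p\,(ep+p-1).
\end{equation}
The left-hand side is at least $k$, and $e+1\leq d$. Hence $dp^2>k$.

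Suppose that $p=1$. If $r\geq2$, then (\ref{both}) gives $2N-d-2<d-2$, which is
false. If $r=1$, then $V$ has rank $2$, so $C\leq1\leq k$, which contradicts the
first inequality in (\ref{both}). Thus $p\geq2$.

Finally, $H(X)$ is simple and contains $(d,0)$-classes, so $p_g(Z)>0$. If $Z$ were
not of general type, its Iitaka fibration would give a family rationally sweeping
out $Z$, whose very general fiber has dimension $d-\kappa(Z)\geq1$ and Kodaira
dimension $0$. Such a fiber has geometric genus at most $1$, which we have just
excluded. \cqfd

\section{\label{s4}Zero-cycles and Fermat hypersurfaces}
{\bf Proof of Corollary \ref{chow}.} Fix $x_0\in X$. By the surjectivity of
$\Gamma_*$ and the countability of Chow varieties, there is a
$\Gamma'\in CH^d(X\times Z)_\Q$ such that $\Gamma_*\Gamma'_*(x)=x-x_0$ for all
$x\in X$. By the generalized Mumford theorem \cite{BS}, $\Gamma'^*\Gamma^*$ is the
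identity on $H^{d,0}(X)$. So $\Gamma^*:H(X)\rightarrow H^d(Z,\Q)$ is non-zero, and
Theorem \ref{main} applies. \cqfd

From now on $X$ is the Fermat hypersurface, with $d\geq3$ and $N<2^d$. As is
customary for Fermat varieties \cite{SK}, we decompose according to the characters
of $\mu_N^{d+1}$. This group acts on the open subset
$$X^0=\{1+x_1^N+\cdots+x_{d+1}^N=0\}\subset(\C^*)^{d+1}.$$
For a character $\chi(\zeta)=\prod\zeta_i^{a_i}$, put $X_\chi=X^0/\ker\chi$. Let
$\cE\rightarrow J=\PP^1\setminus\{0,1,\infty\}$ be the Legendre family of elliptic
curves.

\begin{lemm}\label{quot}
For each $\chi$ there exist a variety $B_\chi$ of dimension $d-1$, a dominant
morphism $B_\chi\rightarrow J$, and a dominant rational map
$\cE\times_JB_\chi\dashrightarrow X_\chi$.
\end{lemm}
{\bf Proof.} Any set of $d$ indices has $2^d>N$ subsets, so two of them have the
same sum $\sum a_i$ modulo $N$. Their difference is a non-zero vector
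$m\in\{-1,0,1\}^{d+1}$, supported on these indices, with
$$\sum a_im_i\equiv0\pmod N.$$
Choose such an $m$ and an index $i_0$ with $m_{i_0}\neq0$. Then choose a second
such vector $m'$ with $m'_{i_0}=0$. The vectors $m$ and $m'$ are linearly
independent.

Thanks to the congruences, the formula
$$(s,t)\cdot(x_i)=(s^{m_i/N}t^{m'_i/N}x_i)$$
defines an action of $(\C^*)^2$ on $(\C^*)^{d+1}/\ker\chi$, with finite
stabilizers. Put $u_i=x_i^N$. The intersection of $X_\chi$ with the orbit of $x$
is the image of the curve
$$1+\sum_iu_i\,s^{m_i}t^{m'_i}=0.$$
For general $x$, the left-hand side is, up to a scalar, a general Laurent
polynomial with a given support. This support lies in the square $[-1,1]^2$, and
contains the origin and at least one other point. So these curves are non-empty,
and they sweep out $X_\chi$ as the orbit moves in its $(d-1)$-dimensional family.

If the origin is not interior to the Newton polygon, the polygon has no interior
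lattice point, and the components of the curves are rational. Then $X_\chi$ is
dominated by some $\PP^1\times B_\chi$. After shrinking $B_\chi$, we choose any
dominant morphism $B_\chi\rightarrow J$. The variety $\cE\times_JB_\chi$ dominates
$\PP^1\times B_\chi$.

If the origin is interior, it is the only interior lattice point, and the curves
have genus $1$. When the constant term tends to infinity, they degenerate to the
boundary of the associated toric surface, a cycle of rational curves. So their
modulus is not constant. After a generically finite base change, the family is a
pull-back of the Legendre family by a dominant map. \cqfd

\noindent{\bf Proof of Theorem \ref{fermat}.} It remains to combine these families
into one connected fibration. For a variety $Y$, write $A(Y)$ for
$CH_0\otimes\Q$ of a smooth projective model. This group is generated by the
points of any dense open subset. Rational maps give push-forwards, and dominant
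generically finite ones also give pull-backs. All these maps are induced by
correspondences.

The $\Q[\mu_N^{d+1}]$-module $A(X)$ is the sum of the subspaces $A(X)^{\ker\chi}$,
and $A(X)^{\ker\chi}$ is the pull-back of $A(X_\chi)$. Number the characters from
$1$ to $n$. Lemma \ref{quot} then gives varieties $Y_i=\cE\times_JB_i$ and
correspondences $\beta_i:A(Y_i)\rightarrow A(X)$ whose images span $A(X)$.

After replacing the $B_i$ by generically finite covers, we may assume that they
all map to one finite cover $J'$ of $J$, with geometrically irreducible generic
fibers. Choose dominant rational maps $B_i\dashrightarrow J'\times\PP^{d-2}$ over
$J'$. Composing them with general automorphisms of $\PP^{d-2}$, we may assume that
no two of their branch divisors have a common component over the geometric generic
point of $J'$. By purity of the branch locus and the simple connectedness of
$\PP^{d-2}$, their Galois closures over this point are linearly disjoint. So the
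generic fiber product $B$ of the $B_i$ over $J'\times\PP^{d-2}$ is irreducible.

Put $Y=\cE\times_JB$ and $Y_0=(\cE\times_JJ')\times\PP^{d-2}$. Let
$h_i:Y\dashrightarrow Y_i$ and $\rho_i:Y_i\dashrightarrow Y_0$ be the natural
maps. Checking on general points, we see that $h_{i*}h_i^*$ is multiplication by
$\deg h_i$, and that $h_{j*}h_i^*$ is a multiple of $\rho_j^*\rho_{i*}$ for
$i\neq j$.

The group $A(Y_0)$ comes from a surface, and $d\geq3$. So all the
$\beta_j\rho_j^*A(Y_0)$ lie in the subspace $A_D\subset A(X)$ spanned by the points
of some proper closed subset $D$. The correspondence
$\Gamma_1=\sum_j\beta_jh_{j*}$ satisfies
$\Gamma_1h_i^*\equiv(\deg h_i)\beta_i$ modulo $A_D$, and therefore
$$A(X)=\Gamma_1A(Y)+A_D.$$
Let $\pi:Y\rightarrow B$ be the projection and $\sigma$ the zero section, so that
$A(Y)=\ker\pi_*\oplus\sigma_*A(B)$. Since $\dim B=d-1$, we can enlarge $D$ so that
$\Gamma_1\sigma_*A(B)\subset A_D$. Then
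\begin{equation}\label{span}
A(X)=\Gamma_1(\ker\pi_*)+A_D.
\end{equation}

We recover $A_D$ from the base of the fibration. We claim that there is a smooth
projective variety $D'$ of dimension $d-1$ and a correspondence
$\iota:A(D')\rightarrow A(X)$ whose image contains $A_D$. More generally, we show
by induction on $j$ that finitely many correspondences
$\iota_i:A(D_i)\rightarrow A(X)$, with $\dim D_i\leq j$, have their images
contained in the image of a single correspondence from a variety of dimension
$\max(j,1)$. For $j=0$, take a curve through the finitely many points involved.

For $j\geq1$, we may assume that $\dim D_i=j$ for all $i$. As above, choose
generically finite maps $D_i\dashrightarrow\PP^j$ whose branch divisors have no
common components, so that the generic fiber product $D'$ is irreducible. Let
$g_i:D'\dashrightarrow D_i$ be the projections. Since $A(\PP^j)=\Q$, we have
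$g_{l*}g_i^*=0$ on cycles of degree $0$ for $l\neq i$. Hence
$A(D')_0\rightarrow\bigoplus A(D_i)_0$ is surjective. We apply this after adding to
the $D_i$ the product with $\PP^{j-1}$ of a smooth curve in $X$ containing $x_0$
and the supports of the cycles $\iota_i(o_i)$, for chosen points $x_0\in X$ and
$o_i\in D_i$. Then the image of $A(D')_0$ under $\sum\iota_ig_{i*}$, together with
$\Q x_0$, contains the images of all the $\iota_i$. Adding a constant
correspondence, which does not affect cycles of degree $0$, we may assume that
some point of $D'$ is sent to $x_0$. This proves the general statement, and the
claim is the case of the components of $D$.

Choose a variety $B'$ of dimension $d-1$ dominating both $B$ and $D'$, and let
$\iota':A(B')\rightarrow A(X)$ be the composite correspondence. Let $Z$ be a smooth
projective model of $\cE\times_JB'$ on which the elliptic fibration $\pi'$ is a
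morphism. Denote by $\sigma'$ its zero section and by $h:Z\dashrightarrow Y$ the
natural map. Define
$$\Gamma=\Gamma_1h_*(1-\sigma'_*\pi'_*)+\iota'\pi'_*.$$
The map $h_*$ is surjective and satisfies
$h_*\sigma'_*\pi'_*=\sigma_*\pi_*h_*$, so it sends $\ker\pi'_*$ onto $\ker\pi_*$.
Hence $\Gamma(\ker\pi'_*)=\Gamma_1(\ker\pi_*)$, while $\Gamma(\sigma'_*A(B'))$
contains $A_D$. By (\ref{span}), $\Gamma:A(Z)\rightarrow A(X)$ is surjective.

As $Z$ is connected, $\Gamma$ multiplies degrees by a constant, which is non-zero
by surjectivity. So $\Gamma$ is also surjective on cycles of degree $0$. Finally
$CH_0(Z)_0$ is divisible, and $CH_0(X)_0$ is torsion-free by Roitman's theorem
\cite{roitman}. A non-zero integral multiple of $\Gamma$ therefore maps
$CH_0(Z)_0$ onto $CH_0(X)_0$. \cqfd

\begin{thebibliography}{99}
\bibitem{andre} Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and the
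theorem of the fixed part, Compositio Math. 82 (1992), 1--24.

\bibitem{BBT} B. Bakker, Y. Brunebarbe, J. Tsimerman, o-minimal GAGA and a
conjecture of Griffiths, Invent. Math. 232 (2023), 163--228.

\bibitem{BFMT} B. Bakker, S. Filipazzi, M. Mauri, J. Tsimerman, Baily--Borel
compactifications of period images and the b-semiampleness conjecture,
arXiv:2508.19215.

\bibitem{BT} B. Bakker, J. Tsimerman, The Ax--Schanuel conjecture for variations
of Hodge structures, Invent. Math. 217 (2019), 77--94.

\bibitem{beauville} A. Beauville, Le groupe de monodromie des familles
universelles d'hypersurfaces et d'intersections compl\`etes, Lecture Notes in
Math. 1194, Springer (1986), 8--18.

\bibitem{BS} S. Bloch, V. Srinivas, Remarks on correspondences and algebraic
cycles, Amer. J. Math. 105 (1983), 1235--1253.

\bibitem{CG} J. Carlson, P. Griffiths, Infinitesimal variations of Hodge structure
and the global Torelli problem, Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers,
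Sijthoff and Noordhoff (1980), 51--76.

\bibitem{CDK} E. Cattani, P. Deligne, A. Kaplan, On the locus of Hodge classes,
J. Amer. Math. Soc. 8 (1995), 483--506.

\bibitem{deligne} P. Deligne, La conjecture de Weil pour les surfaces $K3$,
Invent. Math. 15 (1972), 206--226.

\bibitem{FFS} O. Fujino, T. Fujisawa, M. Saito, Some remarks on the semipositivity
theorems, Publ. RIMS 50 (2014), 85--112.

\bibitem{green} M. Green, A new proof of the explicit Noether--Lefschetz theorem,
J. Differential Geom. 27 (1988), 155--159.

\bibitem{lang} S. Lang, Hyperbolic and Diophantine analysis, Bull. Amer. Math.
Soc. 14 (1986), 159--205.

\bibitem{MM} S. Mori, S. Mukai, The uniruledness of the moduli space of curves of
genus 11, Lecture Notes in Math. 1016, Springer (1983), 334--353.

\bibitem{nori} M. Nori, Algebraic cycles and Hodge theoretic connectivity,
Invent. Math. 111 (1993), 349--373.

\bibitem{roitman} A. Roitman, The torsion of the group of $0$-cycles modulo
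rational equivalence, Ann. of Math. 111 (1980), 553--569.

\bibitem{saito} M. Saito, Mixed Hodge modules, Publ. RIMS 26 (1990), 221--333.

\bibitem{schoen} C. Schoen, Varieties dominated by product varieties, Internat.
J. Math. 7 (1996), 541--571.

\bibitem{SK} T. Shioda, T. Katsura, On Fermat varieties, T\^ohoku Math. J. 31
(1979), 97--115.

\bibitem{voisin} C. Voisin, A geometric application of Nori's connectivity
theorem, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004), 637--656. Statements
are numbered as in the arXiv version of June 2003.
\end{thebibliography}
\end{document}
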